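# The hyperelliptic Torelli group is finitely generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hyperelliptic Torelli group of a closed surface of genus $g$ is finitely generated for every $g\ge3$. The same holds with any number of marked pairs of points. Consequently, the kernel of the Burau representation of $B_n$ at $t=-1$ is finitely generated for every $n\ge7$. Both bounds are sharp. The first step strengthens the Birman exact sequence of Brendle and Margalit: in genus at least two its kernel, a free group of infinite rank, lies in a finitely generated subgroup of the marked hyperelliptic Torelli group.

## 1. Introduction

Let $S_g$ be a closed oriented surface of genus $g$ with a hyperelliptic involution $s$. Throughout, $P\subset S_g$ is a finite, possibly empty, union of pairs of distinct points interchanged by $s$. A homeomorphism is *symmetric* if it commutes with $s$. Let $\mathrm{SMod}(S_g,P)$ be the group of mapping classes of $(S_g,P)$ that have symmetric representatives. The *hyperelliptic Torelli group* $\mathcal{SI}(S_g,P)$ is the kernel of its action on $H_1(S_g,P;\mathbb Z)$. We write $\mathcal{SI}(S_g)$ when $P=\emptyset$, and $\mathcal{SI}(S_g^1)$ for the version with one boundary component.

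### Previous results

Brendle and Margalit [BM, Theorems 1.2 and 4.2] proved that for $g\ge1$ there is a split exact sequence
$$1\to F_\infty\to \mathcal{SI}(S_g,\{p_1,p_2\})\to \mathcal{SI}(S_g)\to 1,\tag{1}$$
where $F_\infty$ is free of infinite rank, and that $\mathcal{SI}(S_g^1)\cong\mathcal{SI}(S_g)\times\mathbb Z$. Using this, Brendle, Margalit and Putman [BMP] proved Hain's conjecture that $\mathcal{SI}(S_g)$ is generated by the Dehn twists about symmetric separating curves. This generating set is infinite.

The group $\mathcal{SI}(S_2)$ is not finitely generated (McCullough–Miller [MM]), and is in fact free (Mess [Me]). Brendle, Childers and Margalit [BCM] showed that for $g\ge2$ the group $\mathcal{SI}(S_g)$ has cohomological dimension $g-1$ and infinitely generated top homology. Spiridonov [Sp] recently described the subgroup of $H_2(\mathcal{SI}(S_3))$ spanned by simple abelian cycles.

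It is recorded in [BMP, §1] as unknown whether $\mathcal{SI}(S_g)$, or even its abelianization, is finitely generated for $g\ge3$; see also [MW, Question 11.6]. To my knowledge, neither question had been answered for any $g\ge 3$. By contrast, finite generation is known for the full Torelli group when $g\ge3$ [J], for the Johnson kernel when $g\ge4$ [EH, CEP], and for the homology of the Torelli group in a stable range [Ga].

### New results

**Theorem A.** *For $g\ge3$, the group $\mathcal{SI}(S_g)$ is finitely generated. So are $\mathcal{SI}(S_g^1)$ and all the groups $\mathcal{SI}(S_g,P)$.*

The proof rests on the following strengthening of (1).

**Theorem B.** *Let $h\ge2$ and $P=P'\sqcup\{p_1,p_2\}$, where $s(p_1)=p_2$. Forgetting $p_1,p_2$ gives an exact sequence*
$$1\to R\to\mathcal{SI}(S_h,P)\to\mathcal{SI}(S_h,P')\to1$$
*in which $R$ is free of infinite rank and is contained in a finitely generated subgroup of $\mathcal{SI}(S_h,P)$. In particular, in (1) with $g=h$, there is a finitely generated subgroup $K\le\mathcal{SI}(S_h)$ such that $F_\infty\rtimes K$ is finitely generated.*

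Theorem A fails for $g=2$ by [MM]. Theorem B fails for $h=1$ by (1), since $\mathcal{SI}(S_1)=1$.

**Corollary C.**

1. *The kernel $\mathcal{BI}_n$ of the unreduced Burau representation of $B_n$ at $t=-1$ is finitely generated if and only if $n\notin\{4,5,6\}$.*
2. *For $g\ge3$, the group $H_1(\mathcal{SI}(S_g);\mathbb Z)$ is finitely generated. Its rank bounds the first Betti number of every finite-index subgroup of $\mathrm{SMod}(S_g)$ that contains $\mathcal{SI}(S_g)$.*
3. *The group $\mathcal{SI}(S_3)$ is finitely generated but not finitely presentable.*

Section 3 proves Theorem B using the Bieri–Neumann–Strebel invariant. The idea of combining this invariant with the symmetry of an arithmetic group comes from [EH, CEP], and our use of ascending links follows Bestvina–Brady [BB]. Section 4 deduces that the stabilizer of a symmetric nonseparating curve lies in a finitely generated subgroup of $\mathcal{SI}(S_g)$. Section 5 shows that finitely many such stabilizers generate $\mathcal{SI}(S_g)$. The proof uses compactness and does not give an explicit generating set.

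## 2. Preliminaries

Homology is integral unless stated otherwise, and $[x,y]=xyx^{-1}y^{-1}$. Standard facts about mapping class groups are in [FM]. We use four published results.

**(BH)** (Birman–Hilden [BH]; see also [BCM, §3].) Let $h\ge2$, and let $W\subset S^2=S_h/s$ be the set of $2h+2$ branch points. Then $\mathrm{SMod}(S_h,P)/\langle s\rangle$ is the group of mapping classes of $S^2$ preserving $W$ and $P/s$. Since $s$ acts on $H_1(S_h)$ by $-1$, the group $\mathcal{SI}(S_h,P)$ embeds in this quotient as a normal subgroup. Its elements fix every point of $W$ [BM, §4].

**(AC)** (A'Campo [A].) The image of $B_{2h+1}\cong\mathrm{SMod}(S_h^1)$ in $\mathrm{Sp}_{2h}(\mathbb Z)$ contains the level 2 congruence subgroup. In particular, this image is finitely presented.

**(BMP)** ([BMP, Theorem A].) The group $\mathcal{SI}(S_g)$ is generated by Dehn twists about symmetric separating curves.

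**(BNS)** ([BNS]; see [St] for this formulation.) For a finitely generated group $J$, let $\Sigma^1(J)$ be the set of nonzero homomorphisms $\chi:J\to\mathbb R$ such that $\{\chi\ge0\}$ spans a connected subgraph of the Cayley graph. This set is independent of the finite generating set and is open in $\mathrm{Hom}(J,\mathbb R)$. A subgroup $M\supseteq[J,J]$ is finitely generated if and only if every nonzero $\chi$ vanishing on $M$ lies in $\Sigma^1(J)$.

### The Birman sequence

Fix $h\ge2$ and $P=P'\sqcup\{p_1,p_2\}$. Let $Q$ and $p$ be the images of $P'$ and $p_1$ in $S^2$. Only the case $Q=\emptyset$ is needed for closed surfaces.

Let $\Gamma$ be the group of mapping classes of $S^2$ preserving $W$ and fixing $Q\cup\{p\}$ pointwise. Put
$$\Lambda=\mathcal{SI}(S_h,P),\qquad F=\pi_1(S^2\setminus(W\cup Q),p),\qquad H=H_1(S_h).$$
Elements of $\Lambda$ act trivially on $\widetilde H_0(P)$, so they fix $P$ pointwise. Thus $\Lambda$ is a normal subgroup of $\Gamma$. Point pushing identifies $F$ with the kernel of the map on $\Gamma$ that forgets $p$, in such a way that $f\gamma f^{-1}=f_*(\gamma)$.

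Call $\gamma\in F$ *even* if it lifts to a closed loop at $p_1$, and *odd* otherwise. Let $F^+$ be the subgroup of even elements. Taking the homology class of the lift gives a surjection $\varepsilon:F^+\to H$. Put $R=\ker\varepsilon$.

Conjugation by an odd element negates $\varepsilon$. Hence $R$ is normal in $F$, and
$$\text{every subgroup of }H=F^+/R\text{ is normal in }F/R.\tag{2}$$
As a nontrivial normal subgroup of infinite index in a free group, $R$ is free of infinite rank.

For $P'=\emptyset$ the next lemma is due to [BM].

**Lemma 2.1.**

(a) *Let $\Delta\subset S^2\setminus Q$ be a closed disc containing exactly one point of $W$, in its interior. Every element of $\mathcal{SI}(S_h,P')$ has a symmetric representative that is the identity over $\Delta$.*

(b) *The forgetful map $\Lambda\to\mathcal{SI}(S_h,P')$ is onto, with kernel $\Lambda\cap F=R$.*

*Proof.* (a) The induced mapping class of $S^2$ fixes $W$ pointwise, so it has a representative that is the identity on $\Delta$. The lift that is the identity over $\Delta$ represents either the given element or its product with $s$. In the second case, first compose with the Dehn twist about a curve just outside $\partial\Delta$. This twist is isotopically trivial relative to $W\cup Q$, while its corresponding lift is isotopic to $s$.

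(b) Let $\beta$ be an arc from $p_2$ to $p_1$. We claim that a symmetric homeomorphism acts trivially on $H_1(S_h,P)$ if it fixes $P$ pointwise, acts trivially on $H_1(S_h,P')$, and fixes $[\beta]$. It suffices to check this rationally. The $(+1)$-eigenspace of $s$ injects into $H_0(P;\mathbb Q)$, and the $(-1)$-eigenspace lies in $H_1(S_h,P';\mathbb Q)+\mathbb Q[\beta]$. The claim follows.

Surjectivity now follows from (a), taking $p\in\Delta$ and $\beta$ over $\Delta$.

By (BH), the kernel is $\Lambda\cap F$. Given $\gamma\in F$, lift the pushing isotopy to $S_h$. It ends at a symmetric homeomorphism $\hat\gamma$ that acts trivially on $H_1(S_h,P')$. The other lift $s\hat\gamma$ acts on $H$ by $-1$. If $\gamma$ is odd, then $\hat\gamma$ swaps $p_1$ and $p_2$. If $\gamma$ is even, the tracks of $p_1$ and $p_2$ have opposite homology classes, so $\hat\gamma_*[\beta]=[\beta]\pm2\varepsilon(\gamma)$. Hence $\Lambda\cap F=R$. ∎

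It follows that $\varepsilon$ extends to a homomorphism $\varepsilon:F^+\Lambda\to H$ with kernel $\Lambda$. This map is $\Gamma$-equivariant, where $f\in\Gamma$ acts on $H$ through its lift fixing $p_1$. By (AC), the image of $\Gamma$ in $\mathrm{Sp}(H)$ contains the level 2 subgroup.

## 3. Proof of Theorem B

Call a subgroup $J$ *admissible* if it is finitely generated and $F^+\le J\le F^+\Lambda$. For such $J$, put
$$\Omega(J)=\{\chi\in\mathrm{Hom}(H,\mathbb R):\ \chi\circ\varepsilon|_J\in\Sigma^1(J)\}.$$
This set is open and invariant under positive scaling. We first show that some $\Omega(J)$ is nonempty, and then that some $\Omega(J)$ contains every nonzero $\chi$.

### 3.1. Squares of simple loops

Let $n=2h+2\ge6$. Place $p$ at the north pole and $W=\{w_1,\dots,w_n\}$ in cyclic order on the equator. Place $Q$ on the equator between $w_5$ and $w_6$.

The *lasso* of a point of $W\cup Q$ is the loop that runs down the meridian, circles the point, and returns. Write $\zeta_i$ for the lasso of $w_i$ and $\xi_q$ for that of $q\in Q$. Orient them so that their product in cyclic order is trivial. The lassos generate $F$, with this as the only relation. Each $\zeta_i$ is odd, and each $\xi_q$ lies in $R$.

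Let $c=x_1\cdots x_r$ be a product of distinct lassos in cyclic order. Its *gap* is the set of lassos strictly after $x_r$ and strictly before $x_1$.

**Lemma 3.1.** *Suppose that exactly three of $x_1,\dots,x_r$ are among the $\zeta_i$. Then $c^2=\tau_{\rm in}\tau_{\rm out}$ for elements $\tau_{\rm in},\tau_{\rm out}\in\Lambda$ such that:*

- *$\tau_{\rm in}$ commutes with each of $x_1,\dots,x_r$;*
- *$\tau_{\rm out}$ commutes with $c$ and with every lasso in the gap.*

*Proof.* Take thin neighbourhoods of the $r$ meridians, together with a small sector at $p$ running from the first meridian to the last. This gives a closed disc, the *inner* disc, whose boundary is a simple loop at $p$ representing $c$. It contains representatives of $x_1,\dots,x_r$. The complementary closed disc, the *outer* disc, contains representatives of $c$ and of the lassos in the gap.

Let $d_{\rm in}$ and $d_{\rm out}$ be the boundaries of slight enlargements of these two discs. They bound an annular neighbourhood of the loop. The point-pushing formula gives
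$$c=(T_{d_{\rm in}}T_{d_{\rm out}}^{-1})^{\pm1},$$
and the two twists commute. The twist $T_{d_{\rm in}}$ is supported off the inner disc, so it commutes with every loop in that disc. The same holds for $T_{d_{\rm out}}$ and the outer disc.

Each of the two curves $d$ has an odd number of branch points on each side. Hence $T_d^2$ lifts to the Dehn twist about a separating curve in $S_h$. That curve is null-homologous, so $T_d^2\in\Lambda$. Take $\tau_{\rm in}=T_{d_{\rm in}}^{\pm2}$ and $\tau_{\rm out}=T_{d_{\rm out}}^{\mp2}$. ∎

### 3.2. A height function

Put
$$I_+=\{1,2,4\},\qquad I_-=\{3,5,6,\dots,n\},$$
and let $y_1=3$, $y_2=y_4=1$, and $y_i=-1$ for $i\in I_-$. Then $\sum_i(-1)^iy_i=0$. So $F$ acts on $\mathbb R$, with $\zeta_i$ acting by $t\mapsto y_i-t$ and each $\xi_q$ acting trivially.

The subgroup $F^+$ acts by translations, and all conjugates of the $\zeta_i^2$ and $\xi_q$ act trivially. Hence $\gamma\in F^+$ translates by $\chi_0(\varepsilon(\gamma))$ for some homomorphism $\chi_0:H\to\mathbb Z$. We have $\chi_0\neq0$, since $\zeta_1\zeta_2$ translates by $2$. As $F\cap\Lambda=R$ acts trivially, the action extends to $F\Lambda$ with $\Lambda$ acting trivially.

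For $x\in F\Lambda$, define its *height* to be $\eta(x)=x\cdot0\in\mathbb Z$. Let $\mathrm{sgn}(x)=\pm1$ record whether $x$ preserves the orientation of $\mathbb R$. Then
$$\eta(xu)=\eta(x)+\mathrm{sgn}(x)\,\eta(u),\qquad \eta(\zeta_i^{\pm1})=y_i.$$

For a sign $e$, call a nonempty word $u$ in the lassos *$e$-ascending* if $e\,\eta(u')>0$ for every nonempty prefix $u'$ of $u$. A letter $\zeta_i$ with $i\in I_e$ is $e$-ascending. If $i,j\in I_e$ and $k\in I_{-e}$, the values of $e\,\eta$ on the successive prefixes of $(\zeta_i\zeta_k\zeta_j)^2$ are
$$|y_i|,\quad |y_i|+|y_k|,\quad |y_i|+|y_k|+|y_j|,\quad |y_k|+|y_j|,\quad |y_j|,\quad 0.\tag{3}$$
In particular, $\zeta_i\zeta_k\zeta_j$ is $e$-ascending.

Apply Lemma 3.1 to each word $c$ in the following table, where $5\le j\le n$ and $q\in Q$. The last two columns give ascending words that commute with $\tau_{\rm out}$. Each is either $c$ itself or a lasso in its gap.

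| $c$ | $(+)$-ascending | $(-)$-ascending |
|---|---|---|
| $\zeta_1\zeta_3\zeta_4,\ \ \zeta_2\zeta_3\zeta_4$ | $c$ | $\zeta_5$ |
| $\zeta_4\zeta_5\zeta_1,\ \ \zeta_4\zeta_5\zeta_2$ | $c$ | $\zeta_3$ |
| $\zeta_3\zeta_4\zeta_j$ | $\zeta_2$ | $c$ |
| $\zeta_j\zeta_2\zeta_3$ | $\zeta_4$ | $c$ |
| $\zeta_1\zeta_2\zeta_3$ | $\zeta_4$ | $\zeta_5$ |
| $\zeta_4\zeta_5\zeta_6$ | $\zeta_2$ | $\zeta_3$ |
| $\zeta_2\zeta_3\zeta_4\xi_q$ | $c$ | $\zeta_6$ |
| $\zeta_3\zeta_4\zeta_5\xi_q$ | $\zeta_1$ | $c$ |

Every word $c$ in the table contains letters indexed by both $I_+$ and $I_-$, and $\tau_{\rm in}$ commutes with these letters. Let $\mathcal T\subset\Lambda$ be the finite set of all the resulting elements $\tau_{\rm in}$ and $\tau_{\rm out}$. We have shown:

**(T1)** For each sign $e$, every $\tau\in\mathcal T$ commutes with some $e$-ascending word.

**(T2)** For every word $c$ in the table, $c^2\in\langle\mathcal T\rangle$.

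### 3.3. One character

**Proposition 3.2.** *There is an admissible $J$ with $\chi_0\in\Omega(J)$.*

*Proof.* Let $X$ be the Cayley graph of $\langle F,\mathcal T\rangle$ with respect to the lassos and $\mathcal T$, with edges given by right multiplication. Edges labelled by a $\zeta_i$ change the height. All other edges preserve both height and sign, and we call them *horizontal*.

We claim that any two vertices of height $\ge0$ are joined by a path of height $\ge0$. Take any path between them, and suppose that its minimal height is $m<0$. Heights are integers, so it suffices to replace this path by one lying strictly above $m$.

*Step 1: remove the horizontal edges at height $m$.* Let $e$ be the sign of the endpoints of such an edge.

If its label is $\tau\in\mathcal T$, use (T1) to choose an $e$-ascending word $u$ commuting with $\tau$. Replace the edge by the path spelled by $u\tau u^{-1}$. All interior vertices of this path lie above $m$.

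If its label is $\xi_q$, let $u=\zeta_2\zeta_3\zeta_4$ when $e=+$, and $u=\zeta_3\zeta_4\zeta_5$ when $e=-$. Replace the edge using the identity
$$\xi_q^{-1}=u\,\xi_q\cdot(u\xi_q)^{-2}\cdot u,$$
where the middle factor is spelled in $\mathcal T^{\pm1}$ by (T2). By (3), all interior vertices again lie above $m$.

*Step 2: remove the remaining vertices at height $m$.* Let $x$ be such a vertex, with sign $e$. Its two neighbours on the path are now higher, so they belong to
$$U_x=\{x\zeta_i^{\pm1}:i\in I_e\}.$$
It suffices to show that any two points of $U_x$ can be joined above height $m$.

Consider the following triples $(i,k,j)$, all of which have $i,j\in I_e$ and $k\in I_{-e}$:
$$\begin{aligned}
e=+:&\quad(1,3,4),\ (2,3,4),\ (4,5,1),\ (4,5,2),\ (2,3,1);\\
e=-:&\quad(3,4,l),\ (l,2,3)\ \text{ for }5\le l\le n,\quad(6,4,5).
\end{aligned}$$
In each case $\zeta_i\zeta_k\zeta_j$ is a word in the table or a cyclic rotation of one. By (T2), we can therefore split the word $(\zeta_i\zeta_k\zeta_j)^2$ as $uv$, with $u$ and $v$ nonempty and $vu\in\langle\mathcal T\rangle$.

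Starting at $x$, follow the closed path $u\,(vu)^{-1}\,v$, with the middle factor spelled in $\mathcal T^{\pm1}$. By (3), all its interior vertices lie above $m$. Thus $x\zeta_i$ and $x\zeta_j^{-1}$ are joined above $m$. Write this as $\zeta_i\sim\zeta_j^{-1}$.

For $e=+$, the five triples give
$$\zeta_1\sim\zeta_4^{-1}\sim\zeta_2\sim\zeta_1^{-1}\sim\zeta_4\sim\zeta_2^{-1}.$$
For $e=-$, they give $\zeta_3\sim\zeta_l^{-1}$ and $\zeta_l\sim\zeta_3^{-1}$ for all $l\ge5$, and also $\zeta_6\sim\zeta_5^{-1}$. In both cases all points of $U_x$ are joined. This proves the claim.

Let $J$ be the index 2 subgroup of $\langle F,\mathcal T\rangle$ consisting of the elements of sign $+$. It is admissible, and $\eta|_J=\chi_0\circ\varepsilon$. For a vertex $x$ of $X$, put $r(x)=x$ if $x\in J$, and $r(x)=x\zeta_3$ otherwise. Then $r(x)\in J$ and $\eta(r(x))\ge\eta(x)$.

As $x,x'$ range over adjacent vertices, the elements $r(x)^{-1}r(x')$ form a finite generating set of $J$. Applying $r$ to the paths given by the claim shows that $\{\eta\ge0\}$ is connected in the corresponding Cayley graph of $J$. ∎

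### 3.4. All characters

**Lemma 3.3.** *If $J\le J'$ are admissible, then $\Omega(J)\subseteq\Omega(J')$.*

*Proof.* Let $\chi\in\Omega(J)$, and write $\chi$ also for $\chi\circ\varepsilon$. Since $J'=F^+(J'\cap\Lambda)$, we may generate $J'$ by a finite generating set of $J$ together with finitely many elements of $\Lambda$.

The part of each coset $xJ$ on which $\chi\ge0$ is nonempty and connected. Indeed, if $z,z'$ lie in it and $\chi(z)\le\chi(z')$, translate by $z$ a path in $J\cap\{\chi\ge0\}$ from $1$ to $z^{-1}z'$.

It remains to join these parts for cosets $xJ$ and $x\lambda J$, where $\lambda\in\Lambda$ is one of the new generators. Choose $t\in F^+$ with $\chi(t)>0$. Then $xt^k\in xJ$, and $xt^k\lambda\in x\lambda J$ because $F^+$ is normal. These two vertices are adjacent, and $\chi\ge0$ on both when $k$ is large. ∎

*Proof of Theorem B.* Exactness is Lemma 2.1.

Let $\Omega$ be the union of all the sets $\Omega(J)$. It is an open cone, and it is nonempty by Proposition 3.2. It is $\Gamma$-invariant because $\Gamma$ permutes the admissible subgroups by conjugation.

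Identify $\mathrm{Hom}(H,\mathbb R)$ with $H\otimes\mathbb R$ using the intersection form. Given $\chi\ne0$, choose an integral vector $v\in\Omega$ with $\langle\chi,v\rangle\ne0$. The even powers of the transvection along $v$ lie in the level 2 subgroup, so they are induced by $\Gamma$. They send $\chi$ to
$$\chi+2k\langle\chi,v\rangle v,\qquad k\in\mathbb Z.$$
This vector lies in $\Omega$ when $k\langle\chi,v\rangle$ is large and positive. Hence $\chi\in\Omega$.

The open sets $\Omega(J)$ therefore cover the unit sphere. Take a finite subcover, and let $J$ be generated by the corresponding admissible subgroups. By Lemma 3.3, $\Omega(J)$ contains every nonzero $\chi$. By (BNS), the group $\ker(\varepsilon|_J)=J\cap\Lambda$ is finitely generated. It contains $R$, as required.

When $P'=\emptyset$, let $K$ be the image of $J\cap\Lambda$ in $\mathcal{SI}(S_h)$. The splitting of (1) gives $J\cap\Lambda=R\rtimes K$. ∎

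## 4. Arc stabilizers lie in finitely generated subgroups

Fix $g\ge3$. Let $G$ be the mapping class group of the sphere with $2g+2\ge8$ marked points, and let $N=\mathcal{SI}(S_g)\trianglelefteq G$.

Call a subset of $N$ *bounded* if it lies in a finitely generated subgroup of $N$. Boundedness is preserved by finite unions, finite products, passage to the generated subgroup, and conjugation by a fixed element of $G$.

An *arc* is an embedded arc joining two distinct marked points and meeting no others. A *3-disc* is a closed disc containing exactly three marked points, all in its interior. Both are considered up to isotopy. We use the following notation.

- For an arc $a$, let $\sigma_a\in G$ be the half-twist about $a$, and let $N_a$ be the stabilizer of $a$ in $N$.
- For a 3-disc $D$, let $B_D\le G$ be the group of classes with a representative that is the identity on $D$, and let $N_D=N\cap B_D$.

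**Lemma 4.1.**

(a) *In the sphere, or in a disc with at least three marked points, any two arcs are joined by a sequence of arcs in which consecutive terms lie in a common 3-disc.*

(b) *Any two 3-discs in the sphere are joined by a sequence of 3-discs in which consecutive terms are disjoint.*

*Proof.* We use Putman's criterion [P]. The mapping class group acts transitively on the objects in question and is generated by the standard half-twists $\sigma_i$. So it suffices to join one object to its image under each $\sigma_i^{\pm1}$.

The standard arc joining points $1,2$ is moved only by $\sigma_2^{\pm1}$. It and its images lie in the standard disc around $1,2,3$. That disc is moved only by $\sigma_3^{\pm1}$. It and its images are disjoint from the standard disc around $5,6,7$. ∎

Collapse an arc $a$ to a point $p$. The remaining $2g$ marked points give the setting of Section 2, with $h=g-1\ge2$ and $Q=\emptyset$. We obtain a surjection $\kappa_a:\mathrm{Stab}_G(a)\to\Gamma$ with kernel $\langle\sigma_a\rangle$. Put
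$$R_a=N_a\cap\kappa_a^{-1}(R).$$
The next lemma is essentially contained in [BM].

**Lemma 4.2.** *The map $\kappa_a$ restricts to an isomorphism $N_a\to\Lambda$. If $a$ lies in a 3-disc $D$, then $N_a=R_aN_D$.*

*Proof.* The preimage $\alpha\subset S_g$ of $a$ is a nonseparating curve, and $\sigma_a$ lifts to $T_\alpha$. The identification $S_g\setminus\alpha=S_h\setminus P$ gives a natural isomorphism
$$H_1(S_g)/\langle[\alpha]\rangle=H_1(S_g,\alpha)\cong H_1(S_h,P).$$
Hence $\kappa_a(N_a)\le\Lambda$. No nontrivial power of $T_\alpha$ acts on homology by $\pm1$, so $\kappa_a$ is injective on $N_a$.

A symplectic automorphism that is trivial modulo $[\alpha]$ is a power of the transvection along $[\alpha]$. So any element of $\kappa_a^{-1}(\Lambda)$ can be multiplied by a power of $\sigma_a$ to lie in $N_a$. This proves surjectivity.

Now suppose $a\subset D$. Clearly $N_D\le N_a$. After the collapse, $D$ becomes a disc $\Delta$ containing $p$ and one branch point. Let $f\in N_a$. By Lemma 2.1(a), its image in $\mathcal{SI}(S_h)$ has a symmetric representative that is the identity over $\Delta$. Extending this by the identity over $D$ gives an element $f'\in N_D$ with the same image in $\mathcal{SI}(S_h)$. By Lemma 2.1(b), $f(f')^{-1}\in R_a$. ∎

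By Theorem B and Lemma 4.2, each $R_a$ is bounded.

**Proposition 4.3.** *Each $N_a$ is bounded.*

*Proof.* For a subgroup $M\le N$, put
$$Z(M)=\{f\in G:\ \{[x,f]:x\in M\}\text{ is bounded}\}.$$
This is a subgroup of $G$, because
$$[x,ff']=[x,f]\cdot f[x,f']f^{-1},\qquad [x,f^{-1}]=f^{-1}[x,f]^{-1}f.$$

Suppose $a\subset D$. For $r\in R_a$ and $x\in N_D$ we have
$$[rx,f]=r\cdot[x,f]\cdot fr^{-1}f^{-1}.$$
Since $R_a$ is bounded and $N_a=R_aN_D$, it follows that $Z(N_a)=Z(N_D)$.

By Lemma 4.1(a), the subgroup $Z(N_a)$ is therefore independent of $a$. It contains $\sigma_a$, which commutes with $N_a$. So it contains every half-twist, and hence equals $G$. Thus $Z(N_D)=G$ for every 3-disc $D$.

The group $B_D$ is a quotient of the braid group $B_{2g-1}$. Let $\mathcal S=\mathcal S^{-1}$ be a finite generating set for it. By the preceding paragraph, the subgroup
$$M=\langle[x,f]:x\in N_D,\ f\in\mathcal S\rangle$$
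is bounded. For $x\in N_D$ and $f\in\mathcal S$ we have $Mfxf^{-1}=Mx$. Since $N_D$ is normal in $B_D$, induction on word length gives
$$Mfxf^{-1}=Mx\qquad\text{for all }x\in N_D,\ f\in B_D.\tag{4}$$

The quotient $B_D/N_D$ is the image of $B_{2g-1}$ in $\mathrm{Sp}_{2g-2}(\mathbb Z)$, which is finitely presented by (AC). Hence $N_D$ is the normal closure in $B_D$ of finitely many elements $x_1,\dots,x_k$. By (4),
$$N_D\le\langle M,x_1,\dots,x_k\rangle.$$
So $N_D$ is bounded, and therefore so is $N_a=R_aN_D$. ∎

## 5. Finitely many stabilizers generate

**Lemma 5.1.** *If an arc $b$ is disjoint from a 3-disc $D$, then $R_b\le\langle N_a:a\subset D\rangle$.*

*Proof.* Collapse $b$ to $p$ and use the notation of Section 2. Enlarge $D$ to a disc $D^+$ that contains the same three branch points and has $p$ on its boundary. Let $F_{\rm in},F_{\rm out}\le F$ be the subgroups represented by loops in $D^+$ and in the complementary closed disc, respectively. They generate $F$, and both contain the odd element $c=\partial D^+$.

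For an arc $a\subset D$, let $C_a\le F_{\rm in}$ be the subgroup represented by loops in $D^+\setminus a$. Put
$$F_a=\langle F_{\rm out},C_a\rangle,\qquad E=\langle R\cap F_a:a\subset D\rangle\le R.$$
Pushing $p$ along a loop in $F_a$ fixes $a$. So under the isomorphism $R_b\cong R$, the subgroup $R\cap F_a$ corresponds to a subgroup of $N_a$. It therefore suffices to show that $E=R$. Note that $F_{\rm out}$ normalizes $E$.

We need three facts.

1. $F_a=(R\cap F_a)\,F_{\rm out}\,C_a$.
2. Every element of $F_{\rm in}$ lies in $(R\cap F_{\rm in})\,C_a$ for some $a\subset D$.
3. $R\cap F_{\rm in}\le E$.

For fact 1, observe that $C_a$ is generated by $C_a\cap F^+$ and the element $c\in F_{\rm out}$. The image of $C_a\cap F^+$ in $F/R$ is normal by (2). So $F_a$ and the set $F_{\rm out}C_a$ have the same image in $F/R$, which gives fact 1.

For facts 2 and 3 we use a flat model. Let $Y$ be the plane $\mathbb R^2$ with the points of $\frac12\mathbb Z^2\setminus\mathbb Z^2$ deleted and each point of $\mathbb Z^2$ replaced by its circle of directions. Then
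$$D^+\setminus W\cong Y/(\mathbb Z^2\rtimes\{\pm1\}).$$
The preimage of $D^+$ in $S_h$ is a one-holed torus whose first homology injects into $H$. Hence $Y$ is the cover of $D^+\setminus W$ corresponding to $R\cap F_{\rm in}$. Base it at a lift $\tilde p$ of $p$ on the circle at $0$.

Let $u\in\mathbb Z^2$ be primitive. The lines $\{x:\det(u,x)\in\frac12+\mathbb Z\}$ project to an arc $a(u)$ in $D^+$, which is isotopic into $D$. The component of the preimage of its complement that contains $\tilde p$ is the strip
$$Y_u=\{x\in Y:|\det(u,x)|<\tfrac12\}$$
around the line $\mathbb Ru$. Paths in $Y_u$ from $\tilde p$ to lifts of $p$ project to elements of $C_{a(u)}$. Every lattice point lies on some line $\mathbb Ru$, so every lift of $p$ lies in some $Y_u$. This proves fact 2.

Any loop in $Y$ lies in a large round disc about $0$. Cut that disc along rays of irrational slope into finitely many sectors, so that the nonzero points of $\frac12\mathbb Z^2$ in each sector lie on a single ray. By van Kampen's theorem, the loop is a product of loops at $\tilde p$, each lying in the union of one sector and the circle at $0$. Narrowing the sector homotopes such a loop into some $Y_u$, so it represents an element of $R\cap C_{a(u)}$. This proves fact 3.

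Now consider the set $\mathcal U=\bigcup_{a\subset D}EF_a$. It contains $1$ and is closed under right multiplication by $F_{\rm out}$. We check that it is also closed under right multiplication by $F_{\rm in}$.

Let $f\in F_a$ and $x\in F_{\rm in}$. By fact 1, $f=rvw$ with $r\in E$, $v\in F_{\rm out}$ and $w\in C_a$. By facts 2 and 3, $wx=r'w'$ with $r'\in E$ and $w'\in C_{a'}$ for some arc $a'\subset D$. Then
$$fx=r\,(vr'v^{-1})\,vw'\in EF_{a'}.$$

Thus $\mathcal U=F$. In particular, any element of $R$ can be written as $rf$ with $r\in E$ and $f\in F_a$ for some $a$. Then $f\in R\cap F_a\le E$. So $R=E$. ∎

**Lemma 5.2.** *Let $D$ be a 3-disc and $b_0$ an arc disjoint from it. Then $N$ is generated by $N_{b_0}$ and the groups $N_a$ with $a\subset D$.*

*Proof.* Let $L$ be the subgroup they generate. Call an arc $a$ *good* if $N_a\le L$. Call a 3-disc *good* if every arc in it is good and some arc disjoint from it is good. Thus $D$ is good.

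Let $D_1$ be any good 3-disc. Suppose that $b$ and $b'$ are arcs disjoint from $D_1$ that lie in a common 3-disc $D_2$, and that $b'$ is good. Lemma 5.1 gives $R_b\le L$, and we also have $N_{D_2}\le N_{b'}\le L$. By Lemma 4.2,
$$N_b=R_bN_{D_2}\le L,$$
so $b$ is good. Applying Lemma 4.1(a) in the disc complementary to $D_1$, we conclude that every arc disjoint from $D_1$ is good.

It follows that every 3-disc disjoint from a good 3-disc is good. By Lemma 4.1(b), all 3-discs are good, and hence all arcs are good.

A symmetric separating curve in $S_g$ projects to a simple closed curve in the sphere, which is disjoint from some arc $a$. The corresponding Dehn twist therefore lies in $N_a\le L$. By (BMP), $L=N$. ∎

*Proof of Theorem A.* Since $2g+2\ge3+3+2$, we can choose two 3-discs $D,D'$ and an arc $b_0$ that are pairwise disjoint. Fix an arc $b\subset D'$.

By Proposition 4.3, $N_b$ lies in a finitely generated subgroup of $N$. Applying Lemma 5.2 to the generators of that subgroup, we find finitely many arcs $a_1,\dots,a_k\subset D$ such that
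$$N_b\le L:=\langle N_{b_0},N_{a_1},\dots,N_{a_k}\rangle.$$

The mapping classes supported in $D'$ fix $b_0,a_1,\dots,a_k$, so they normalize $L$. They also act transitively on the arcs in $D'$. Hence $N_{b'}\le L$ for every arc $b'\subset D'$. Lemma 5.2, applied now to $D'$ and $b_0$, gives $L=N$.

By Proposition 4.3, $L$ is bounded. So $N=\mathcal{SI}(S_g)$ is contained in a finitely generated subgroup of itself, which means that it is finitely generated.

The same follows for $\mathcal{SI}(S_g^1)\cong\mathcal{SI}(S_g)\times\mathbb Z$. For marked surfaces, induct on $|P|$. By Theorem B, $\mathcal{SI}(S_g,P)$ is generated by a finitely generated subgroup containing $R$, together with lifts of finitely many generators of $\mathcal{SI}(S_g,P')$. ∎

*Proof of Corollary C.* (1) For $g\ge1$ we have
$$\mathcal{BI}_{2g+1}\cong\mathcal{SI}(S_g)\times\mathbb Z,\qquad \mathcal{BI}_{2g+2}\cong\mathcal{SI}(S_g,\{p_1,p_2\})\cong F_\infty\rtimes\mathcal{SI}(S_g);$$
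see [BM] and [BMP, §1]. So Theorem A covers $n\ge7$. The remaining cases are known. The group $\mathcal{BI}_n$ is cyclic for $n\le3$, we have $\mathcal{BI}_4\cong F_\infty$, and both $\mathcal{BI}_5$ and $\mathcal{BI}_6$ surject onto $\mathcal{SI}(S_2)$.

(2) The first statement is immediate from Theorem A. Let $M$ be a finite-index subgroup of $\mathrm{SMod}(S_g)$ containing $\mathcal{SI}(S_g)$. By (AC), $M/\mathcal{SI}(S_g)$ has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$. It therefore has Kazhdan's property (T), and hence finite abelianization. So $H_1(\mathcal{SI}(S_g);\mathbb Q)\to H_1(M;\mathbb Q)$ is onto.

(3) This follows from Theorem A and the fact that $H_2(\mathcal{SI}(S_3))$ is not finitely generated [BCM]. ∎
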